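\documentclass[aip,jmp,onecolumn,amsmath,amssymb,showkeys,preprint,tightenlines]{revtex4-1}
\def\D{{\rm d}}
\def\PVI{{\rm P_{VI}}}
\def\Im{\mathop{\rm Im}\nolimits}
\def\tr{\mathop{\rm tr}\nolimits}
\def\diag{\mathop{\rm diag}\nolimits}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}

\begin{document}

\title{Global distribution of the poles of $\PVI$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth and the distribution of the poles of solutions of the
sixth Painlev\'e equation $\PVI$ on the whole universal covering, for all values
of the parameters. Firstly, the holonomy of a Lax pair written in elliptic
coordinates is shown to measure the velocity of the solution, and its growth
defines a function $\ell$ on the boundary of the covering. Secondly, near an
irrational boundary point where $\ell>0$, the rescaled solution tends to an
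elliptic function. Finally, on the unit disk, the Nevanlinna characteristic is
$(\cA+o(1))/(1-r)$, with $\pi\cA$ the mean of $\ell^2$. If the monodromy traces
are unbounded, then $\cA>0$, no value is deficient, and the poles are
equidistributed with density $\ell^2$. If they are bounded, the characteristic
is $O(\log^2(1-r))$.
\end{abstract}

\keywords{sixth Painlev\'e equation; movable poles; value distribution;
Lax pair; elliptic representation; Fricke cubic.}

\maketitle
\tableofcontents

% ======================================================================
\section{Introduction}

Every solution $u(x)$ of the equation
\begin{eqnarray}
\frac{\D^2u}{\D x^2}&=&\frac12\left[\frac1u+\frac1{u-1}+\frac1{u-x}\right]
\left(\frac{\D u}{\D x}\right)^2
-\left[\frac1x+\frac1{x-1}+\frac1{u-x}\right]\frac{\D u}{\D x}\nonumber\\
&&+\frac{u(u-1)(u-x)}{2x^2(x-1)^2}\left[\theta_\infty^2-\theta_0^2\frac{x}{u^2}
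+\theta_1^2\frac{x-1}{(u-1)^2}+(1-\theta_x^2)\frac{x(x-1)}{(u-x)^2}\right]
\label{eqPVI}
\end{eqnarray}
is meromorphic on the universal covering of $\CC\setminus\{0,1\}$
\cite{Painleve,HL}. This theorem gives the nature of the movable singularities,
but neither their number nor their location.

The covering becomes explicit in the variables of Picard \cite{Picard}, which
R.~Fuchs \cite{Fuchs}, Painlev\'e \cite{Painleve} and Manin \cite{Manin} applied
to arbitrary parameters. Let $y=\Im\tau>0$, let $\wp$ be the Weierstrass function
of the lattice $\Lambda=\ZZ+\tau\ZZ$, and put
$(\omega_\infty,\omega_0,\omega_1,\omega_x)=(0,1/2,\tau/2,(1+\tau)/2)$ and
$e_j=\wp(\omega_j)$. The substitution
\begin{equation}
x=\frac{e_x-e_0}{e_1-e_0},\qquad u=\frac{\wp(U)-e_0}{e_1-e_0}
\label{eqPicard}
\end{equation}
turns (\ref{eqPVI}) into
\begin{equation}
U''=-\frac1{8\pi^2}\sum_{j=\infty,0,1,x}\theta_j^2\,\wp'(U+\omega_j),
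\qquad U'=\frac{\D U}{\D\tau}.
\label{eqElliptic}
\end{equation}
Thus $u$ is a meromorphic function of $\tau$ in the upper half-plane, or of
$\zeta=(\tau-i)/(\tau+i)$ in the unit disk.

For the five lower equations, growth and value distribution have been studied
since Boutroux \cite{Boutroux}, see the monographs \cite{GLS,Steinmetz}. For
$\PVI$, the results known to us are of three kinds. Garnier \cite{Garnier},
Jimbo \cite{Jimbo} and Guzzetti \cite{Guzzetti} described solutions near one
fixed singular point, and Guzzetti located the poles which accumulate there.
Brezhnev \cite{Brezhnev} described the poles on the whole half-plane for the
explicit solutions of Picard and Hitchin. Eremenko, Gabrielov and Hinkkanen
\cite{EGH} found the solutions which omit all of $0,1,x,\infty$. For a general
solution, the global distribution of the poles, and even the order of growth on
the disk, have to our knowledge remained unknown.

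Like Conte \cite{Conte}, we work with the elliptic representation. He treats a Lax pair of $\PVI$ as a
moving frame on a surface, one coordinate of which is the spectral parameter. He
carries this frame to elliptic coordinates, in which $U$ and the spectral
parameter lie on the same torus, and he insists on a polynomial dependence on the
$\theta_j$, so that no value of them is exceptional. Among the frames discussed
there, the one due to Zotov \cite{Zotov} contains $U'$ only on its diagonal. Its
holonomy is conserved, and we use it to measure $U'$.

A few notations are needed to state the results. We denote by $R=R(\tau)$ the
hyperbolic distance from $i$ to $\tau$, so that $r=|\zeta|=\tanh(R/2)$, and by
$\xi(\tau)\in\RR\cup\{\infty\}$ the end of the geodesic ray from $i$ through
$\tau$. The measure $\D\nu=\D\xi/(\pi(1+\xi^2))$ is the normalized angle in the
disk, and $T(r,u)$, $N(r,a)$ are the Nevanlinna functions of $u$ in the variable
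$\zeta$. To each primitive vector $\alpha=(m,n)\in\ZZ^2$ corresponds a simple
closed curve on the four-punctured sphere and a monodromy trace $t_\alpha$, which
is a first integral of $\PVI$ (section \ref{secLax}). We put
\[
F(\alpha)=\log(2+|t_\alpha|),\qquad |\alpha|=\sqrt{m^2+n^2}.
\]

We prove three results. They hold for all complex $\theta_j$ and for every
solution $u$.

\begin{enumerate}
\item For every irrational $\xi$, the limit
\begin{equation}
\ell(\xi)=\lim_{-m/n\to\xi}\frac{F(\alpha)}{|\alpha|}
\label{eqEll}
\end{equation}
exists. The function $\ell$ is bounded, and continuous on the irrationals. Define
\[
\cA(I)=\frac1\pi\int_I\ell^2\,\D\nu,\qquad \cA=\cA(\RR).
\]
Then $\cA=0$ if and only if the traces $t_\alpha$ are bounded.

\item Let $\tau_k$ tend to an irrational $\xi$ with $\ell(\xi)>0$, and let
$x(\tau_k)\to x_*\in\CC\setminus\{0,1\}$. Along a subsequence, the functions
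\[
s\mapsto u\left(\tau_k+s\,e^{-R(\tau_k)/2}\,\Im\tau_k\right)
\]
converge, locally uniformly on $\CC$ for the spherical metric, to an elliptic
function of order two. Its critical values are $\infty,0,1,x_*$, and its period
parallelogram has area $4\pi^2/\ell(\xi)^2$.

\item If the traces are bounded, then $T(r,u)=O(\log^2(1-r))$. Otherwise, as
$r\to1$, for every $a\in\CC\cup\{\infty\}$ and also for $a=x(\tau)$,
\begin{equation}
T(r,u)\sim N(r,a)\sim\frac{\cA}{1-r},
\label{eqMainT}
\end{equation}
and for every arc $I$ of the boundary, counting multiplicities,
\begin{equation}
\#\{\tau:\ u(\tau)=a,\ |\zeta|\le r,\ \xi(\tau)\in I\}
=\frac{\cA(I)+o(1)}{(1-r)^2}\,.
\label{eqMainN}
\end{equation}
\end{enumerate}

The poles correspond to $a=\infty$. In particular, the order of $u$ in the disk
is either $1$ or $0$, and the monodromy decides which.

Section \ref{secGeometry} collects the necessary facts on the half-plane and on
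(\ref{eqElliptic}). Section \ref{secLax} relates the traces to the velocity. The
three results are then proved in sections \ref{secFricke}, \ref{secLocal} and
\ref{secCount}. Formulae for theta functions are gathered in the Appendix. The
letters $C,c$ denote positive constants which may depend on the solution; any
other dependence is shown by a subscript.

% ======================================================================
\section{Classical geometry of the elliptic coordinates}
\label{secGeometry}

\subsection{The half-plane}

For $\alpha=(m,n)\in\RR^2$ put $\alpha_\tau=m+n\tau$ and
$\|\alpha\|_\tau=|\alpha_\tau|/\sqrt y$. If ${\bf d}=(d_1,d_2)$ is a unit vector
with $-d_1/d_2=\xi(\tau)$, then
\begin{equation}
\|\alpha\|_\tau^2=e^{-R}\langle\alpha,{\bf d}\rangle^2
+e^{R}\langle\alpha,{\bf d}^\perp\rangle^2 .
\label{eqNorm}
\end{equation}
This is clear for $\tau=ie^R$, and follows in general by a rotation. Under $\nu$,
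the direction of $\bf d$ is uniformly distributed.

The \emph{height} of $\tau$ is
$H(\tau)=1/\min_{\alpha\in\ZZ^2\setminus0}\|\alpha\|_\tau^2$. One has
$\sqrt3/2\le H\le e^R$, and $H$ is bounded exactly when $x$ stays in a compact
subset of $\CC\setminus\{0,1\}$. By (\ref{eqNorm}), $H>Y$ requires an integer
vector with $0<|\alpha|<e^{R/2}Y^{-1/2}$ whose angle with $\bf d$ has a sine less
than $e^{-R/2}Y^{-1/2}/|\alpha|$. Summing over $\alpha$, we find on every circle
$R={\rm const}$
\begin{equation}
\nu\{H>Y\}\le C/Y,\qquad \int H\,\D\nu\le C(1+R).
\label{eqCusp}
\end{equation}

The modular transformations
$(\tau,U)\mapsto((a\tau+b)/(c\tau+d),\,U/(c\tau+d))$ preserve (\ref{eqPicard})
and (\ref{eqElliptic}), up to a relabelling of the half-periods \cite{Manin}. We
call \emph{reduced frame} at $\tau$ one in which $\tau$ lies in the standard
fundamental domain. In such a frame $y=H$ and the shortest period is $1$. We
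denote by $\alpha_1,\alpha_2$ the integer vectors of the original frame which
become the periods $1,\tau$. Thus
\begin{equation}
\|\alpha_1\|_\tau=H^{-1/2},\qquad \|\alpha_2\|_\tau\le CH^{1/2}.
\label{eqReduced}
\end{equation}

\subsection{The velocity}

We define the \emph{velocity} $p$ and the \emph{speed} $\rho$ by
\begin{equation}
p=U'-\frac{\Im U}{y},\qquad \rho=|p|\sqrt y .
\end{equation}
The velocity is unchanged if a fixed real combination of $1$ and $\tau$ is added
to $U$. A modular transformation multiplies it by $c\tau+d$. Hence $\rho$ is a
single valued function of $\tau$, and $\rho$ and $p\,\alpha_\tau$ do not depend
on the frame.

As a smooth substitute for the length of the shortest period we use
$\sigma=(\sum_{\varpi\in\Lambda\setminus0}|\varpi|^{-4})^{-1/4}$. In a reduced
frame $c\le\sigma<1$, and the derivatives of $\sigma$ of order $k$ are
$O(y^{-k})$. Let $w_j$ be the difference between $U$ and the nearest point of
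$\omega_j+\Lambda$. For $0<\delta\le1/16$, we say that $\tau$ is
\emph{$\delta$-regular} if
\[
|w_j|\ge\delta\sigma\quad\hbox{for every $j$ such that }\theta_j\ne0 .
\]

Where $|w_j|\le\sigma/4$, the function $W=w_j^2$ is holomorphic in $\tau$,
because it is a holomorphic function of $\tau$ and of $u$ (of $1/u$ if
$j=\infty$). There (\ref{eqElliptic}) reads
$w_j''=\theta_j^2/(4\pi^2w_j^3)+w_jf(W,\tau)$ with $f$ holomorphic. Consequently
\begin{eqnarray}
WW''&=&\frac12W'^2+\frac{\theta_j^2}{2\pi^2}+2W^2f,\label{eqW2}\\
W'''&=&4W'f+2W\,(f_WW'+f_\tau).\label{eqW3}
\end{eqnarray}
By (\ref{eqW2}), the zeros of $W$ are simple if $\theta_j\ne0$ and double
otherwise. The only singularities of $U$ are therefore isolated square root
branch points, and $\rho^2$ is locally integrable.

% ======================================================================
\section{From the elliptic Lax pair to the velocity}
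\label{secLax}

\subsection{The frame and its holonomy}

Let $\vartheta$ be the odd Jacobi theta function of $\Lambda$, and
\[
\varphi(w,z)=\frac{\vartheta'(0)\,\vartheta(w+z)}{\vartheta(w)\vartheta(z)},\qquad
X(w,z)=\frac12\sum_j\theta_j\,e^{2\pi iz\,\partial_\tau\omega_j}\varphi(w+\omega_j,z).
\]
The pair of Zotov \cite{Zotov,Conte} is, in our normalization,
$\partial_z\Psi=\cM\Psi$, $2\pi i\,\partial_\tau\Psi=\cL\Psi$, with
\begin{equation}
\cM=\begin{pmatrix}-\pi iU'&X(U,z)\\X(-U,z)&\pi iU'\end{pmatrix},\qquad
\cL=\begin{pmatrix}0&X_w(U,z)\\X_w(-U,z)&0\end{pmatrix}.
\label{eqLax}
\end{equation}
It relies on three identities, checked in the Appendix:
\begin{eqnarray}
&&2\pi i\,\partial_\tau X=\partial_w\partial_zX,\label{eqXa}\\
&&X(w,z)X(-w,z)=V(z,\tau)-\frac14\sum_j\theta_j^2\wp(w+\omega_j),\label{eqXb}\\
&&X(w,z+2)=X(w,z),\quad X(w,z+2\tau)=e^{-4\pi iw}X(w,z),\quad
X(w,-z)=-X(-w,z),\qquad\label{eqXc}
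\end{eqnarray}
where $V$ is independent of $w$. In the condition
$2\pi i\,\partial_\tau\cM-\partial_z\cL+[\cM,\cL]=0$, the off-diagonal entries
vanish by (\ref{eqXa}). The diagonal ones reduce to (\ref{eqElliptic}) by the
$w$-derivative of (\ref{eqXb}).

Put $D=\diag(e^{-2\pi iU},e^{2\pi iU})$ and
$J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. By (\ref{eqXc})
and its $w$-derivative, if $\Psi(z)$ solves both equations, so do $\Psi(z+2)$,
$D^{-1}\Psi(z+2\tau)$ and $J\Psi(-z)$. For a primitive $\alpha=(m,n)$, continue a
fundamental solution along a line of direction $\alpha_\tau$ which avoids
$\Lambda$. Then
\[
\Psi(z+2\alpha_\tau)=D^n\Psi(z)B_\alpha,
\]
with $B_\alpha\in{\rm SL}_2(\CC)$ independent of $\tau$. We define
$t_\alpha=\tr B_\alpha$. It keeps its value under any continuation of $U$.

The group of maps $z\mapsto\pm z+2\varpi$, $\varpi\in\Lambda$, acts freely on
$\CC\setminus\Lambda$, and the quotient is a sphere with four punctures. Since
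$JDJ=D^{-1}$, the system $\partial_z\Psi=\cM\Psi$ descends to this sphere. Its
monodromy around each puncture has determinant $-1$. Multiplying each of these
four matrices by $i$ gives a representation in ${\rm SL}_2(\CC)$. The above line
projects to the simple closed curve of slope $\alpha$, on which this
representation has trace $-t_\alpha$. In particular $t_\alpha=t_{-\alpha}$, and
the choice of the line is irrelevant.

We can therefore use the Fricke relation \cite{Jimbo,Goldman}: for every basis
$(\alpha,\beta)$ of $\ZZ^2$, the numbers $t_{\alpha+\beta}$ and
$t_{\alpha-\beta}$ are the two roots $Z$ of
\begin{equation}
Z^2-t_\alpha t_\beta Z+t_\alpha^2+t_\beta^2=c_1Z+c_2t_\alpha+c_3t_\beta+c_4 .
\label{eqFricke}
\end{equation}
The $c_i$ belong to a finite set, determined by the traces around the punctures.

\subsection{The holonomy measures the velocity}

\emph{At a $\delta$-regular point, in a reduced frame, and for
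$\alpha\in\{\alpha_1,\alpha_2,\alpha_1+\alpha_2\}$,}
\begin{equation}
\Big|F(\alpha)-2\pi\,|\Im(p\,\alpha_\tau)|\Big|\le C_\delta|\alpha_\tau| .
\label{eqKey}
\end{equation}
It is essential that $C_\delta$ does not depend on the height.

\textbf{First step}. We pass to a unitary gauge. Put $\eta=\Im U/y$ and
$\Phi=\diag(e^{\pi i\eta z},e^{-\pi i\eta z})\Psi$. Then
\begin{equation}
\partial_z\Phi=\begin{pmatrix}-\pi ip&N_+\\N_-&\pi ip\end{pmatrix}\Phi,\qquad
N_\pm=\frac12\sum_j\theta_j\,\psi(\pm U+\omega_j,z),
\label{eqUnitary}
\end{equation}
where $\psi(w,z)=e^{2\pi iz\Im w/y}\varphi(w,z)$. The factor $D^n$ is replaced by
the diagonal unitary matrix with entries
$\exp(\pm2\pi i\Im(\overline{\alpha_\tau}U)/y)$. The function $\psi$ depends on
the lattice and not on its basis (Appendix), so we may work in a reduced frame.

For each of the three vectors $\alpha$, the lines of direction $\alpha_\tau$
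through the lattice points are spaced by $y/|\alpha_\tau|\ge c$. We integrate
midway between two of them. By (\ref{eqPsiBound}), $|N_\pm|\le K=K_\delta$ on
this path, whose length is $l=2|\alpha_\tau|$.

\textbf{Second step}. Let $\pm\mu$ be the real parts of the diagonal entries of
(\ref{eqUnitary}) with respect to arc length, with $\mu\ge0$. Then
$\mu l=2\pi|\Im(p\,\alpha_\tau)|$. Gronwall's lemma gives
$2+|t_\alpha|\le4e^{(\mu+K)l}$, which is the upper bound in (\ref{eqKey}).

The lower bound is trivial if $\mu\le2K$. Otherwise, number the components so
that the first one has the rate $+\mu$, and put $q=\Phi_2/\Phi_1$. On $|q|=1$ the
derivative of $\log|q|$ is at most $-2\mu+2K<0$. The disk $|q|\le1$ is thus
preserved by the flow, and also by the unitary factor. The holonomy therefore has
an eigenvector in this disk. Along the corresponding solution, $\log|\Phi_1|$
increases at a rate at least $\mu-K$. The eigenvalue has modulus at least
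$e^{(\mu-K)l}$ and the determinant is $1$, whence
$2+|t_\alpha|\ge e^{(\mu-K)l}$. This proves (\ref{eqKey}).

% ======================================================================
\section{From the Fricke cubic to the function $\ell$}
\label{secFricke}

The growth of traces along the Farey tree was studied by Bowditch
\cite{Bowditch}, and for the four-punctured sphere by Maloni, Palesi and Tan
\cite{MPT}. Its comparison with the Euclidean algorithm appears in \cite{SV}. We
follow these ideas, but we need an estimate valid for every representation.

\textbf{First step}. \emph{There is a constant $K>0$ and, for every basis
$(\alpha,\beta)$, a sign $\epsilon=\epsilon(\alpha,\beta)$, such that for both
choices of $\pm$}
\begin{equation}
\Big|F(\alpha\pm\beta)-|F(\alpha)\pm\epsilon F(\beta)|\Big|\le K .
\label{eqTropical}
\end{equation}

Suppose $A=2+|t_\alpha|\ge B=2+|t_\beta|$. The roots of (\ref{eqFricke}) have the
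sum $t_\alpha t_\beta+O(1)$ and the product $t_\alpha^2+t_\beta^2+O(A)$. If $A$
is bounded, there is nothing to prove. If $A$ is large, the larger root has
modulus between $cAB$ and $CAB$. The lower bound comes from the sum when $B$ is
large, and from the product when $B$ is bounded. The smaller root is then
$O(A/B)$. When $A/B$ is large, the product is comparable to $A^2$, so this root
has modulus at least $cA/B$. The two values of $F$ are thus $\log A+\log B+O(1)$
and $\log A-\log B+O(1)$, which is (\ref{eqTropical}).

\textbf{Second step}. \emph{For every basis $(\alpha,\beta)$, let $v$ be the
linear form with $v(\alpha)=F(\alpha)$ and $v(\beta)=\epsilon F(\beta)$. For all
coprime $k,l\ge0$,}
\begin{equation}
\Big|F(k\alpha+l\beta)-|v(k\alpha+l\beta)|\Big|\le3K(k+l).
\label{eqCone}
\end{equation}

Each primitive vector inside the cone arises exactly once as a sum
$\gamma=\alpha'+\beta'$, when one starts from $(\alpha,\beta)$ and repeatedly
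replaces a pair $(\alpha',\beta')$ by its two children $(\alpha',\gamma)$ and
$(\gamma,\beta')$. Define $f=\pm F$ recursively: $f=v$ on $\alpha$ and $\beta$,
and $f(\gamma)$ has the sign of $f(\alpha')+f(\beta')$ (either sign if this sum
is zero). Call a pair \emph{good} if

(i) $f(\alpha')f(\beta')$ has the sign $\epsilon(\alpha',\beta')$, or

(ii) $\min(F(\alpha'),F(\beta'))\le K$.

\noindent By (\ref{eqTropical}), $|f(\gamma)-f(\alpha')-f(\beta')|$ is at most
$K$ in case (i), and at most $3K$ in case (ii).

The children of a good pair are good. By symmetry it suffices to consider
$(\alpha',\gamma)$, and we may assume $F(\alpha')>K$ and $F(\gamma)>K$. With
$\epsilon'=\epsilon(\alpha',\gamma)$, inequality (\ref{eqTropical}) says that
$F(\beta')$ is within $K$ of $|F(\gamma)-\epsilon'F(\alpha')|$.

In case (i), $F(\beta')$ is also within $K$ of $|f(\gamma)-f(\alpha')|$. If
$f(\alpha')f(\gamma)$ had the sign $-\epsilon'$, these two absolute values would
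differ by $2\min(F(\alpha'),F(\gamma))>2K$, which is impossible.

In case (ii), $F(\beta')\le K<F(\alpha')$, so $f(\gamma)$ has the sign of
$f(\alpha')$. Moreover $\epsilon'=1$, since $\epsilon'=-1$ would give
$F(\beta')>K$.

All pairs are therefore good. The quantity $|f-v|+3K$ is then subadditive under
$\gamma=\alpha'+\beta'$, and it equals $3K$ at $\alpha$ and at $\beta$. This
gives (\ref{eqCone}).

\textbf{Third step}. Applied to the coordinate quadrants, (\ref{eqCone}) yields
\begin{equation}
F(\alpha)\le C|\alpha| .
\label{eqLinear}
\end{equation}
An irrational direction is interior to cones, spanned by bases $(\alpha,\beta)$
lying in one quadrant, for which $M=\min(|\alpha|,|\beta|)$ is as large as we
wish. On such a cone $k+l\le\sqrt2\,|\gamma|/M$, where $\gamma=k\alpha+l\beta$.
Hence $F(\gamma)/|\gamma|$ differs by at most $3\sqrt2K/M$ from
$|v(\gamma)|/|\gamma|$, which is a continuous function of the direction. It
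follows that the limit (\ref{eqEll}) exists and is continuous on the irrationals.
It is bounded by (\ref{eqLinear}).

If $\cA=0$, then $\ell\equiv0$ by continuity. Passing to the limit in
(\ref{eqCone}) gives $|v(k\alpha+l\beta)|\le3K(k+l)$ for all real $k,l\ge0$.
Hence $F(\alpha)\le3K$ for every primitive $\alpha$. The converse is obvious, and
the first result is proved.

% ======================================================================
\section{Elliptic asymptotics at the boundary}
\label{secLocal}

\textbf{First step}. \emph{The speed at regular points.} Applying (\ref{eqKey})
to $\alpha_1$ and $\alpha_2$, we find at any $\delta$-regular point
\[
\rho\le C\left(H^{1/2}F(\alpha_1)+H^{-1/2}F(\alpha_2)\right)+C_\delta H^{1/2}.
\]
By (\ref{eqLinear}) and (\ref{eqNorm}), $F(\alpha)\le Ce^{R/2}\|\alpha\|_\tau$.
With (\ref{eqReduced}) this gives
\begin{equation}
\rho^2\le Ce^R+C_\delta H,\qquad\hbox{and}\qquad
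\rho^2\le C_\delta H\ \hbox{ if the traces are bounded.}
\label{eqRhoBound}
\end{equation}

Now let $\delta$-regular points of bounded height tend to an irrational $\xi$. We
claim that
\begin{equation}
4\pi^2\rho^2e^{-R}\longrightarrow\ell(\xi)^2 .
\label{eqRhoLimit}
\end{equation}
The three vectors $\alpha$ of (\ref{eqKey}) have bounded norms $\|\alpha\|_\tau$.
By (\ref{eqNorm}), $|\alpha|=O(e^{R/2})$ and
$\langle\alpha,{\bf d}^\perp\rangle\to0$, so their slopes $-m/n$ tend to $\xi$.
For the linear form $v_\tau(\alpha)=2\pi\Im(p\,\alpha_\tau)$, formulae
(\ref{eqKey}) and (\ref{eqEll}) then give
\[
v_\tau(\alpha)^2=\ell(\xi)^2\langle\alpha,{\bf d}\rangle^2+o(e^R)
\]
on these three vectors. The trace of a quadratic form with respect to
$\|\cdot\|_\tau$ is a linear combination of its values on
$\alpha_1,\alpha_2,\alpha_1+\alpha_2$, with bounded coefficients. This trace is
$4\pi^2\rho^2$ for $v_\tau^2$, and $e^R$ for $\langle\cdot,{\bf d}\rangle^2$.
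This proves (\ref{eqRhoLimit}).

\textbf{Second step}. \emph{Rescaling at regular points.} Let $\tau_k$ be
$\delta$-regular points of bounded height with $\rho(\tau_k)\to\infty$. Work in
reduced frames, with $U(\tau_k)$ in the period parallelogram. Along a
subsequence, the labelling of the half-periods is fixed, $\tau_k\to\tau_*$ and
$U(\tau_k)\to U_*$. Put $s=p(\tau_k)(\tau-\tau_k)$, and let $\mathcal Z$ be the
discrete set of those $s$ for which $U_*+s$ is congruent, for the limit lattice,
to an $\omega_j$ with $\theta_j\ne0$. By regularity $0\notin\mathcal Z$.

At $s=0$ we have $\D U/\D s\to1$. As long as $U$ stays in a compact set away from
the singular half-periods, (\ref{eqElliptic}) gives
$\D^2U/\D s^2=O(|p(\tau_k)|^{-2})$. Hence $U\to U_*+s$ along every path in
$\CC\setminus\mathcal Z$ which starts at $0$, uniformly near that path.

Near $s_0\in\mathcal Z$ we use (\ref{eqW3}), which has no singularity at $W=0$
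and reads
\[
\frac{\D^3W}{\D s^3}=O(|p(\tau_k)|^{-2})\left(1+\left|\frac{\D W}{\D s}\right|\right).
\]
At a point of a small circle about $s_0$, the function $W$ and its derivatives
tend to those of $(s-s_0)^2$. By this equation, $W\to(s-s_0)^2$ in the whole
disk. Since $u$ is single valued, we conclude that, locally uniformly on $\CC$,
\begin{equation}
u\longrightarrow\frac{\wp(U_*+s)-e_0}{e_1-e_0}\quad\hbox{for the lattice }\ZZ+\tau_*\ZZ .
\label{eqLocal}
\end{equation}
In the variable $\tau$, a period parallelogram of this function has hyperbolic
area asymptotic to $\rho(\tau_k)^{-2}$.

One more consequence will be needed. The points $s$ at distance at least
$2\delta$ from $\mathcal Z$ are eventually $\delta$-regular. Hence, for any fixed
$K$ and large $k$,
\begin{equation}
\parbox{0.8\textwidth}{every point within hyperbolic distance $K/\rho(\tau_k)$ of
$\tau_k$ is within distance $1/\rho(\tau_k)$ of a $\delta$-regular point.}
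\label{eqDense}
\end{equation}
This holds along the whole sequence, since it holds along a subsequence of every
subsequence.

\textbf{Third step}. \emph{Arbitrary points.} Let $\tau_k$ be as in the second
result, so that $H(\tau_k)\le Y$ for some $Y$. Let $\mathcal D_k$ be the
hyperbolic disk of radius $1$ about $\tau_k$.

If $\delta$ is small enough, each $\mathcal D_k$ contains a $\delta$-regular
point. Otherwise, by connectedness, $|w_j|<\delta\sigma$ on all of $\mathcal D_k$
for a single $j$ with $\theta_j\ne0$. In a reduced frame, Cauchy's inequalities
bound $W$, $W'$ and $W''$ at the center by $C_Y\delta^2$. Then (\ref{eqW2}) gives
$|\theta_j|^2\le C_Y\delta^4$, which is false for small $\delta$.

Fix such a $\delta$ and put $\varepsilon_k=e^{-R(\tau_k)/2}$. By
(\ref{eqRhoLimit}) and $\ell(\xi)>0$, there is $C_0$ such that, for large $k$,
\[
\varepsilon_k/C_0\le1/\rho\le C_0\varepsilon_k
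\]
at all $\delta$-regular points within distance $2$ of $\tau_k$. Suppose that a
point of $\mathcal D_k$ is within $C_0\varepsilon_k$ of a $\delta$-regular point.
By (\ref{eqDense}), applied at that regular point, the same is true of every
point within $\varepsilon_k$ of it, once $k$ is large. We now walk from a regular
point of $\mathcal D_k$ to $\tau_k$ along a geodesic, in steps of length at most
$\varepsilon_k$. This shows that $\tau_k$ is within $C_0\varepsilon_k$ of a
$\delta$-regular point.

Formulae (\ref{eqLocal}) and (\ref{eqRhoLimit}) at that point give the second
result. Indeed, on the scale $\varepsilon_k$, the change of center and the change
of frame amount in the limit to a Euclidean motion.

% ======================================================================
\section{Counting the poles}
\label{secCount}

Let $\Delta$ and $\D A$ be the hyperbolic Laplacian and area. Put
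$G_r=\max(0,\log(r/|\zeta|))$ and $r=\tanh(R/2)$, where $R$ now denotes the radius
of the disk considered. Jensen's formula states that the mean of a function $h$
on the circle of radius $R$ equals $h(i)+\frac1{2\pi}\int G_r\,\Delta h\,\D A$,
with the usual modification if $h$ has a logarithmic singularity at $i$. We note
that $\int G_r\,\D A=O(1+R)$.

\subsection{Proof of the third result}

\textbf{First step}. \emph{The characteristic is an integral of the speed:}
\begin{equation}
T(r,u)=2\int G_r\,\rho^2\,\D A+O(1+R).
\label{eqT}
\end{equation}
The form $\rho^2\D A$ is the Betti form of the section $U$, and (\ref{eqT}) is the
analogue of the integral formula for the canonical height \cite{CDMZ}.

Let $S(w)=y^{1/4}|\vartheta(w)|e^{-\pi(\Im w)^2/y}$, which is even, periodic and
modular invariant, and put $h=\log S(U)$. Since $\Im U$ is harmonic,
$\Delta((\Im U)^2/y)=2\rho^2$. The order of a pole of $u$ is the order of the
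zero of $w_\infty^2$. Near any branch point, $h$ is given by the same formula
with $w_j$ in place of $U$ and an even or odd theta function in place of
$\vartheta$. There $(\Im w_j)^2/y$ has a bounded gradient, so it contributes no
point mass. Hence
\[
\Delta h\,\D A=\pi\,(\hbox{counting measure of the poles})
-\left(2\pi\rho^2+\tfrac14\right)\D A .
\]
Jensen's formula gives
$N(r,\infty)=2\int h\,\D\nu+2\int G_r\rho^2\D A+O(1+R)$, the first integral being
taken on the circle. We add $\int\log^+|u|\,\D\nu$ to both sides. By
(\ref{eqLogu}), $\log^+|u|+2h=O(H)$, and (\ref{eqCusp}) gives (\ref{eqT}). In the
same way $\log|x|=O(H)$ gives $T(r,x)=O(1+R)$.

\textbf{Second step}. \emph{For every $\varepsilon>0$ there is $\delta$ such
that}
\begin{equation}
(1-2\varepsilon)\int G_r\,\rho^2\,\D A\le
\int_{\delta\hbox{-}\rm regular}G_r\,\rho^2\,\D A+C_\varepsilon(1+R).
\label{eqRegular}
\end{equation}

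For small $\delta$ there is a smooth radial function $\chi$ on $\CC$, supported
in $|w|<1/4$, whose Euclidean Laplacian $\chi_2$ satisfies $\chi_2\ge1$ for
$|w|\le\delta$ and $\chi_2\ge-\varepsilon$ everywhere. It suffices to choose such
a radial $\chi_2$ with integral zero. Define
\[
g=\frac{\sigma^2}{y}\sum_{j:\ \theta_j\ne0}\chi(w_j/\sigma).
\]
This function is bounded and independent of the frame, and at most one of its
terms is nonzero at any point. Its gradient is locally bounded, so $\Delta g$ has
no point mass at the branch points.

We compute in a reduced frame. There each derivative of $\sigma$ or of $1/y$
gains a factor $1/y$, and $w_j'=p+O(1/y)$ on the support of $g$. Therefore
\[
\Delta g=\chi_2(w_j/\sigma)\,y|w_j'|^2+O_\varepsilon(|w_j'|+1/y)
=\chi_2(w_j/\sigma)\,\rho^2+O_\varepsilon(\rho+1).
\]
It follows that $\Delta g\ge-2\varepsilon\rho^2-C_\varepsilon$ everywhere, and
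that $\Delta g\ge(1-2\varepsilon)\rho^2-C_\varepsilon$ at the points which are
not $\delta$-regular. Since $g$ is bounded, Jensen's formula gives
$\int G_r\Delta g\,\D A=O_\varepsilon(1)$, and (\ref{eqRegular}) follows.

\textbf{Third step}. \emph{Upper bounds.} Let $Q(t)$ be the mean, on the circle
of radius $t$, of the function equal to $\rho^2$ at the $\delta$-regular points
and to $0$ elsewhere. The integral on the right of (\ref{eqRegular}) is
\begin{equation}
2\pi\int_0^R\log\frac{\tanh(R/2)}{\tanh(t/2)}\;Q(t)\,\sinh t\;\D t .
\label{eqPolar}
\end{equation}

If the traces are bounded, then $Q(t)\le C_\delta(1+t)$ by (\ref{eqRhoBound}) and
(\ref{eqCusp}). Taking $\varepsilon=1/4$, we obtain $T(r,u)=O(1+R^2)$, as
announced.

In general, the points with $H>Y$ contribute at most
$C/Y+C_\delta(1+t)e^{-t}$ to $e^{-t}Q(t)$. On the other points $e^{-t}\rho^2$ is
bounded, and (\ref{eqRhoLimit}) applies in each irrational direction. By Fatou's
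lemma, letting $Y\to\infty$, we get $\limsup e^{-t}Q(t)\le\cA/(4\pi)$. Now
\[
\int_0^R\log\frac{\tanh(R/2)}{\tanh(t/2)}\,e^t\sinh t\,\D t\sim\frac{e^R}2
\sim\frac1{1-r}\,.
\]
Combining (\ref{eqT}), (\ref{eqRegular}) and (\ref{eqPolar}), and letting
$\varepsilon\to0$, we obtain
\begin{equation}
T(r,u)\le\left(\tfrac12\cA+o(1)\right)e^R .
\label{eqUpper}
\end{equation}

\textbf{Fourth step}. \emph{Lower bound.} Assume $\cA>0$. By the second result
and (\ref{eqCusp}), $u$ is not constant. Fix $a$. Let $m_R$ be the measure which
gives the mass $e^{-2R}$ to the point $(\xi(\tau),R(\tau)-R)$ for each solution
$\tau$ of $u=a$, with multiplicity. Put
\[
\D m=\frac1{2\pi}\,\ell(\xi)^2e^{2t}\,\D\nu(\xi)\,\D t .
\]
One has $G_r(\tau)\ge2(e^{-R(\tau)}-e^{-R})$ for $R(\tau)\le R$. The first main
theorem of Nevanlinna, applied to $u-x$ if $a=x$, gives
$N(r,a)\le T(r,u)+O(1+R)$. Hence, by (\ref{eqUpper}),
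\begin{equation}
2\int_{t<0}(e^{-t}-1)\,\D m_R\le e^{-R}N(r,a)+o(1)\le\frac{\cA}2+o(1)
=2\int_{t<0}(e^{-t}-1)\,\D m+o(1).
\label{eqMass}
\end{equation}
Replacing $R$ by $R+{\rm const}$, we also see that $m_R$ is bounded on compact
sets.

Fix $K$ and $Y$. Let $n_K(\tau)$ be the number of $a$-points within hyperbolic
distance $Ke^{-R(\tau)/2}$ of $\tau$. The elliptic function of the second result
takes each value twice in a parallelogram of area $4\pi^2/\ell^2$ and of diameter
at most $C_Y/\ell$. By Hurwitz's theorem, when $\tau$ tends to an irrational
$\xi$ with $H(\tau)\le Y$,
\begin{equation}
\liminf n_K(\tau)\ge\frac{K^2\ell(\xi)^2}{2\pi}-C_YK .
\label{eqHurwitz}
\end{equation}
This is trivially true if $\ell(\xi)=0$.

For a continuous $f(\xi,t)\ge0$ with compact support, consider
\[
e^{-2R}\int f(\xi(\tau),R(\tau)-R)\,\frac{e^{R(\tau)}}{\pi K^2}\,n_K(\tau)\,\D A .
\]
An $a$-point $\tau'$ is counted for a set of centers $\tau$ of area asymptotic to
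$\pi K^2e^{-R(\tau')}$. This expression is therefore $\int f\,\D m_R+o(1)$. On
the other hand, $\D A=2\pi\sinh(R+t)\,\D t\,\D\nu$. By (\ref{eqHurwitz}),
(\ref{eqCusp}) and Fatou's lemma, its lower limit is at least
$\int f\,\D m-C_{f,Y}/K-C_f/Y$. Letting $K\to\infty$ and then $Y\to\infty$, we
get
\begin{equation}
\liminf_{R\to\infty}\int f\,\D m_R\ge\int f\,\D m .
\label{eqLower}
\end{equation}

\textbf{Last step}. On $t<0$, the positive measures $(e^{-t}-1)\,\D m_R$ dominate
$(e^{-t}-1)\,\D m$ in the limit, by (\ref{eqLower}). By (\ref{eqMass}) their
total masses are asymptotically no larger. They therefore converge to it weakly,
with no loss of mass, and (\ref{eqMass}) is an asymptotic equality. With
(\ref{eqUpper}), this proves (\ref{eqMainT}).

Finally, integrate the function equal to $1/(e^{-t}-1)$ on $I\times(-\infty,-1]$
and to $0$ elsewhere. It is bounded, and continuous $m$-almost everywhere. The
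number of $a$-points with $\xi(\tau)\in I$ and $R(\tau)\le R-1$ is thus
$(\cA(I)/4+o(1))\,e^{2(R-1)}$. Since $e^R\sim2/(1-r)$, this is (\ref{eqMainN}).

\subsection{Comparison with existing results}

For the solutions of Picard, all $\theta_j$ vanish and $U=\nu_1+\nu_2\tau$. Then
$t_\alpha=2\cos2\pi(m\nu_2-n\nu_1)$, so that
\[
\ell(\xi)=\frac{2\pi\,|\Im\nu_1+\xi\Im\nu_2|}{\sqrt{1+\xi^2}},\qquad
\cA=2\pi\left((\Im\nu_1)^2+(\Im\nu_2)^2\right).
\]
This can be checked directly. The poles are double, and they lie at the points
$\tau=-(m-\nu_1)/(n-\nu_2)$ of the upper half-plane. To leading order, the
condition $|\zeta|\le r$ confines $(m,n)$ to a disk of radius
$((\Im\nu_1)^2+(\Im\nu_2)^2)^{1/2}/(1-r)$. Twice its area is $\cA/(1-r)^2$.

The poles located in \cite{Guzzetti} accumulate at a single rational point of the
boundary. By (\ref{eqMainN}), when $\cA>0$, any such family is a vanishing
proportion of all the poles.

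\textit{Remark}. The traces are bounded exactly when the monodromy has a bounded
orbit under the mapping class group. Cantat and Loray \cite{CL} proved that such
an orbit is either finite or contained in the real locus of a Fricke cubic with
real coefficients. Formulae (\ref{eqMainT}) and (\ref{eqMainN}) therefore apply
to every solution whose monodromy is of neither kind.

% ======================================================================
\section{Conclusion}

For arbitrary parameters, we have obtained (i) a boundary function $\ell$
attached to the monodromy of any solution of $\PVI$, (ii) the elliptic behaviour
of the solution near the irrational boundary points where $\ell>0$, and (iii) the
exact growth and the distribution of all values whenever the traces are
unbounded.

Two questions are left open.

(i) For bounded traces we have only the upper bound $O(\log^2(1-r))$. We do not
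know whether it can be lowered to $O(|\log(1-r)|)$.

(ii) The proof gives no explicit remainder in (\ref{eqMainN}).

% ======================================================================
\appendix
\section{Formulae for the theta function}

The function $\varphi$ is symmetric, and it satisfies the classical identities
\cite{Weil,Zotov}
\begin{eqnarray*}
&&\varphi(w+1,z)=\varphi(w,z),\quad\varphi(w+\tau,z)=e^{-2\pi iz}\varphi(w,z),\quad
\varphi(-w,-z)=-\varphi(w,z),\\
&&2\pi i\,\partial_\tau\varphi=\partial_w\partial_z\varphi,\qquad
\varphi(w,z)\varphi(-w,z)=\wp(z)-\wp(w).
\end{eqnarray*}
Formulae (\ref{eqXa}) and (\ref{eqXc}) follow term by term, since
$\partial_\tau\omega_j$ and $\omega_j-\tau\partial_\tau\omega_j$ both belong to
$\{0,1/2\}$. The product $X(w,z)X(-w,z)$ is an even elliptic function of $w$, so
it has no residue at the half-periods. Its double poles come only from the
products of two terms with the same index, which equal
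$\frac14\theta_j^2(\wp(z)-\wp(w+\omega_j))$. This gives (\ref{eqXb}).

As a function of $z$, $\psi(w,z)$ is characterized by three properties: its poles
are simple and lie on $\Lambda$, its residue at $0$ is $1$, and
\[
\psi(w,z+\varpi)=e^{2\pi i\Im(\overline\varpi w)/y}\,\psi(w,z),\qquad\varpi\in\Lambda .
\]
Since $y$ is the covolume of $\Lambda$, these properties do not involve a basis.
Moreover,
\[
|\psi(w,z)|=y^{1/4}|\vartheta'(0)|\,\frac{S(w+z)}{S(w)S(z)}\,.
\]

Let $d(w)=\min(1,{\rm dist}(w,\Lambda))$ and $b(t)=\{t\}(1-\{t\})$, where $\{t\}$
is the fractional part. In a reduced frame, the product formula for $\vartheta$
gives, with absolute constants,
\begin{equation}
|\vartheta'(0)|\asymp e^{-\pi y/4},\qquad
S(w)\asymp y^{1/4}\,d(w)\,e^{\pi y\,(b(\Im w/y)-1/4)} .
\label{eqS}
\end{equation}
The function $b$ is periodic, concave on $[0,1]$ and zero at the integers, hence
subadditive. Therefore, uniformly in the height,
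\begin{equation}
|\psi(w,z)|\le\frac{C}{d(w)\,d(z)}\,.
\label{eqPsiBound}
\end{equation}

Finally, $\psi(\omega_0,z)^2=\wp(z)-e_0$, so that (\ref{eqPicard}) gives
\[
|u|=\left(\frac{S(U+\omega_0)\,S(\omega_1)}{S(U)\,S(\omega_x)}\right)^2 ,
\]
and the same formula with $U=\omega_x$ gives $|x|$. In a reduced frame,
$\max(d(U),d(U+\omega_0))\ge1/4$. By (\ref{eqS}),
\begin{equation}
\log^+|u|+2\log S(U)=O(H),\qquad\log|x|=O(H).
\label{eqLogu}
\end{equation}

\end{document}
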